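# The Robin gap of convex domains: counterexamples, and a uniform bound in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Robin fundamental gap conjecture of Andrews, Clutterbuck and Hauer in every dimension $n\ge2$ and for every finite positive Robin parameter. We also determine when the diameter of a convex domain bounds the Robin gap from below at all. In the plane it does, uniformly in the parameter. For $n\ge3$ it does not, and finitely many consecutive gaps can be prescribed to any accuracy. The planar bound rests on the critical point method of De Regibus and Grossi. Our examples also disprove conjectures of Smits and Laugesen.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$ is a bounded convex domain with diameter $D$ and outer normal $\nu$. For $0\le\alpha<\infty$, let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of
$$-\Delta u=\lambda u\ \text{ in }\Omega,\qquad \partial_\nu u+\alpha u=0\ \text{ on }\partial\Omega .$$
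The associated form is $Q(\phi)=\int_\Omega|\nabla\phi|^2+\alpha\int_{\partial\Omega}\phi^2$. Write $\Gamma(\Omega,\alpha)=\lambda_2-\lambda_1$, and let $\gamma(D,\alpha)$ be the gap of an interval of length $D$. The function $\gamma(D,\cdot)$ increases strictly from $\pi^2/D^2$ to $3\pi^2/D^2$ [S], [L, Theorem 2.1].

The interval minimizes the gap at given diameter for Neumann conditions (Payne–Weinberger [PW]) and for Dirichlet conditions (Andrews–Clutterbuck [AC]). Smits [S] considered the Robin problem in 1996. Andrews, Clutterbuck and Hauer [ACH1] proposed the following; see also [L] and [K, Conjecture 1].

**Robin gap conjecture.** $\Gamma(\Omega,\alpha)\ge\gamma(D,\alpha)$ for every convex $\Omega$ and every $\alpha>0$.

### Previous results

- The conjecture holds for boxes [L]. Its one-dimensional version with a convex potential holds [ACH2, AK].
- If the ground state is log-concave, then $\Gamma\ge\pi^2/D^2$. However, log-concavity can fail, even in the plane [ACH1].
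- On a smooth uniformly convex domain, the ground state is strictly log-concave once $\alpha$ exceeds a threshold depending on the domain (Crasta–Fragalà [CF]; see also [YZ]).
- For negative $\alpha$, the gap can be arbitrarily small at fixed diameter (Kielty [K]).

To my knowledge, for $n\ge2$ and $0<\alpha<\infty$ it was not known whether $\Gamma$ has any positive lower bound in terms of $D$ and $\alpha$.

Three related questions concern a fixed convex domain and $\alpha>0$. Smits conjectured that $\Gamma$ increases with $\alpha$ [L, Conjecture A]. Laugesen conjectured that $\lambda_2$ is concave in $\alpha$ [L, Conjecture C]. Both hold for boxes and balls [L, DS1]. Laugesen also conjectured, for all Lipschitz domains, that $\lambda_2/\lambda_1$ decreases with $\alpha$. Dai and Sun [DS2] recently gave nonconvex counterexamples and left the convex case open.

### New results

**Theorem 1.** For every bounded convex $\Omega\subset\mathbb R^2$ and every $\alpha\ge0$,
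$$\Gamma(\Omega,\alpha)\ge 10^{-8}D^{-2}.$$

**Theorem 2.** Let $n\ge2$.

(a) For all $\alpha,D>0$ there are convex domains in $\mathbb R^n$ of diameter $D$ whose gaps tend to $\gamma(D,\pi\alpha/4)<\gamma(D,\alpha)$. Thus the Robin gap conjecture is false.

(b) There are a convex $\Omega\subset\mathbb R^n$ and $0<\alpha_1<\alpha_2$ with $\Gamma(\Omega,\alpha_1)>\Gamma(\Omega,\alpha_2)$.

(c) There is a convex $\Omega\subset\mathbb R^n$ for which $\alpha\mapsto\lambda_2$ is not concave on $(0,\infty)$.

In the plane, the examples are thin stadiums, pentagons and trapezoids, respectively.

**Theorem 3.** Let $n\ge3$.

(a) Fix $\alpha,D>0$ and $k\ge1$. The vectors $(\lambda_2-\lambda_1,\dots,\lambda_{k+1}-\lambda_k)$ of convex domains in $\mathbb R^n$ of diameter $D$ are dense in $[0,\infty)^k$. In particular, the infimum of $\Gamma$ is $0$.

(b) For all $\alpha>0$ and $k\ge1$, there is a convex domain whose ground state has a superlevel set with at least $k$ components.

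(c) There is a convex domain for which $\alpha\mapsto\lambda_2/\lambda_1$ is not decreasing on $(0,\infty)$.

So the diameter controls the Robin gap exactly when $n\le2$. The constant in Theorem 1 is not optimized, and I do not know whether it can be replaced by $\pi^2$.

### Method

De Regibus and Grossi [DG], extending Cabré and Chanillo [CC], study uniqueness of the critical point of stable Robin solutions in the plane. They use stability and the differentiated boundary condition to exclude singular points from the nodal sets of directional derivatives. They then continue in $\alpha$ from the Dirichlet end.

We use this idea as a substitute for log-concavity. Section 2 gives a short variant of their argument for the ground state. Section 3 turns uniqueness of the critical point into a quantitative bound along segments, and then into a gap estimate.

The counterexamples come from dimension reduction on thin domains, a standard technique (see [BMT] for Robin tubes). They exploit a fact familiar from Cheeger sets: cutting off a corner can lower the ratio of perimeter to volume.

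We will use the following standard continuity statement.

**Lemma 4.** If bounded convex domains $\Omega_i$ converge to a convex domain $\Omega$ in Hausdorff distance, then $\lambda_j(\Omega_i,\alpha)\to\lambda_j(\Omega,\alpha)$.

*Proof.* Put the origin in $\Omega$. The radial functions $\rho_i$ converge uniformly to $\rho$. By convexity, their gradients converge boundedly almost everywhere. Pull back by $z\mapsto(\rho_i/\rho)(z/|z|)\,z$. The resulting forms on $H^1(\Omega)$ are uniformly elliptic, and all their coefficients converge boundedly almost everywhere to those for $\Omega$.

Min–max and dominated convergence give the upper bound. Weak lower semicontinuity, with compactness of the embedding and the trace, gives the lower bound. ∎

## 2. The planar ground state has one peak

In this section $\Omega\subset\mathbb R^2$ is smooth, its boundary has curvature $\kappa>0$, and $\alpha>0$. Let $u$ be the positive ground state with $\int u^2=1$. It is smooth and positive on $\overline\Omega$.

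**Proposition 5** (cf. [DG]). The function $u$ has exactly one critical point, and every set $\{z\in\Omega:u(z)>t\}$ is connected.

*Proof.* Put $w=\log u$, so that
$$\Delta w=-\lambda_1-|\nabla w|^2<0,\qquad w_\nu=-\alpha .$$
Fix a unit vector $e$ and let $p=\partial_ew=\partial_eu/u$. Then $\Delta p+2\nabla w\cdot\nabla p=0$. The function $p$ is analytic in $\Omega$. It is nonconstant, because $p=\mp\alpha$ where $\nu=\pm e$. Hence $p$ has no interior local extremum.

*Step 1: a boundary identity.* Let $\tau$ be the unit tangent, and let double subscripts denote entries of the Hessian. Differentiating $w_\nu=-\alpha$ along the boundary gives $w_{\tau\nu}=-\kappa w_\tau$. At a boundary point write $e=a\tau+b\nu$. Then
$$p=aw_\tau-\alpha b,\qquad p_\tau=aw_{\tau\tau}+bw_{\tau\nu},\qquad p_\nu=aw_{\tau\nu}+bw_{\nu\nu}.$$
Consequently
$$ab\,p_\tau+a^2p_\nu=a^2b\,\Delta w-\kappa(p+\alpha b).\tag{1}$$

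Every component of $\{p<0\}\subset\overline\Omega$ contains a local minimum of $p$, necessarily on $\partial\Omega$. There $p_\tau=0$ and $p_\nu\le0$, so the left side of (1) is nonpositive. If $b\le0$, the right side is positive.

So every component of $\{p<0\}$ meets the boundary arc $\{e\cdot\nu>0\}$. Replacing $e$ by $-e$, every component of $\{p>0\}$ meets $\{e\cdot\nu<0\}$.

*Step 2: no singular zeros.* The exterior regions
$$E_\pm=\{\xi+t\nu(\xi):\ \xi\in\partial\Omega,\ \pm e\cdot\nu(\xi)>0,\ t>0\}$$
are disjoint and path connected. By Step 1, the same is true of $X_-=\{p<0\}\cup E_+$ and $X_+=\{p>0\}\cup E_-$.

Suppose that $\partial_eu$ and its gradient vanish at $z\in\Omega$. Since $(\Delta+\lambda_1)\partial_eu=0$, its leading Taylor term at $z$ is a harmonic polynomial of degree at least two. There are therefore four short segments issuing from $z$ on which $p$ has signs $-,+,-,+$ in cyclic order.

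Join the two negative segments within $X_-$, and the two positive segments within $X_+$. This gives two closed plane curves that meet only at $z$ and cross there. That is impossible, since closed plane curves have intersection number zero modulo two.

As $e$ was arbitrary, every critical point of $u$ is nondegenerate.

*Step 3: continuation.* There are no critical points on $\partial\Omega$, since $u_\nu<0$. By simplicity of $\lambda_1$ and Schauder estimates, $u$ depends continuously on $\alpha\in(0,\infty)$ in $C^2(\overline\Omega)$. By Step 2 and the implicit function theorem, the number of critical points is locally constant in $\alpha$. For large $\alpha$ it is one, because $u$ is then strictly log-concave [CF, Theorem 1.1]. So it is always one.

Finally, let $U$ be a component of $\{z\in\Omega:u>t\}$. A maximum point of $u$ on $\overline U$ is a local maximum relative to $\overline\Omega$. It is not on $\partial\Omega$, since $u_\nu<0$. Thus $U$ contains the critical point. ∎

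## 3. Proof of Theorem 1

The case $\alpha=0$ is [PW]. By Lemma 4, we may keep the assumptions of Section 2.

Let $d$ be the distance to $\partial\Omega$; it is concave on $\Omega$. Let $r$ be the inradius and $W$ the minimal width. We use the classical inequalities
$$W\le3r,\qquad \tfrac12r|\partial\Omega|\le|\Omega|\le WD .$$
Testing with a constant, and with the Dirichlet ground state of an inscribed disc, gives
$$\lambda_1\le\min\{2\alpha/r,\ 6/r^2\}.\tag{2}$$

**Lemma 6.** $|\nabla u|\le2u/d$ in $\Omega$.

*Proof.* Let $k=\sqrt{\lambda_1}$ and $0<s<d(z)$. Use polar coordinates at $z$, with $\theta=0$ in the direction of $\nabla u(z)$. On the circle of radius $s$, the means of $u$ and $u\cos\theta$ are $u(z)J_0(ks)$ and $|\nabla u(z)|J_1(ks)/k$.

Since $u>0$, the number $ks$ is below the first zero of the Bessel function $J_0$. Hence $J_1(ks)$ and $J_2(ks)$ are positive. The identity $J_0(x)+J_2(x)=2J_1(x)/x$ now gives
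$$|\nabla u(z)|\frac{J_1(ks)}k\le u(z)J_0(ks)\le u(z)\frac{2J_1(ks)}{ks}.$$
Let $s\to d(z)$. ∎

The superlevel sets of $u$ need not be convex [ACH1]. The next lemma shows that their connectedness nevertheless limits how far $u$ can dip along a segment, however long the segment is.

**Lemma 7.** If $a,b\in\Omega$ and $d(a),d(b)\ge\rho>0$, then
$$\min\{u(a),u(b)\}\le\Big(1+\frac{\pi W}{\rho}\Big)\min_{[a,b]}u .$$

*Proof.* Let $\zeta$ minimize $u$ on $[a,b]$, and suppose $u(\zeta)<t<\min\{u(a),u(b)\}$. By Proposition 5, a simple polygonal arc in $\Omega\cap\{u>t\}$ joins $a$ to $b$. It has a subarc with endpoints $a'\in[a,\zeta)$ and $b'\in(\zeta,b]$ that is otherwise disjoint from $[a,b]$. This subarc and $[a',b']$ bound a Jordan domain $G\subset\Omega$.

Choose a conformal map $\Phi$ from the strip $\{0<\operatorname{Im}\xi<1\}$ onto $G$ that takes the real axis onto $(a',b')$, with $\Phi(0)=\zeta$. The function $u\circ\Phi$ is bounded and superharmonic. It is at least $u(\zeta)$ on the lower edge and at least $t$ on the upper edge. Hence
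$$u(\Phi(\xi))\ge u(\zeta)+(t-u(\zeta))\operatorname{Im}\xi .$$

By Schwarz reflection, $\Phi$ extends holomorphically to $\{|\operatorname{Im}\xi|<1\}$. Its values lie in $\Omega\cup\Omega^*$, where $\Omega^*$ is the reflection of $\Omega$ in the line through $a$ and $b$. The last inequality is an equality at $\xi=0$, so differentiation there gives
$$t-u(\zeta)\le|\nabla u(\zeta)|\,|\Phi'(0)|.\tag{3}$$

We use Landau's theorem with Ahlfors's constant [A]: the image of a holomorphic function $h$ on the unit disc contains discs of every radius less than $|h'(0)|/2$. Apply it to
$$h(z)=\Phi\Big(\frac2\pi\log\frac{1+z}{1-z}\Big).$$
Then $\Omega\cup\Omega^*$ contains discs of every radius $R<2|\Phi'(0)|/\pi$.

A disc of radius $R$ covered by two strips of width $W$ satisfies $R\le W$. Indeed, lift the strips to the sphere of radius $R$ over the disc; each covers area at most $2\pi RW$. Thus $|\Phi'(0)|\le\pi W/2$.

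Since $d(\zeta)\ge\rho$, Lemma 6 and (3) give $t\le(1+\pi W/\rho)\,u(\zeta)$. ∎

Put $\delta=r/16$ and $K=\{d\ge\delta\}$.

**Lemma 8.** For every $f\in C^1(\overline\Omega)$ there is a constant $c$ such that
$$\int_Ku^2(f-c)^2\le2\cdot10^7D^2\int_\Omega u^2|\nabla f|^2 .$$

*Proof.* Let $z_0$ maximize $u$ on $K$. Let $B$ be the disc of radius $\delta/4$ about $z_0$, and let $c$ be the mean of $f$ on $B$.

For $y\in B$ we have $d(y)\ge3\delta/4=3r/64$. Integrating Lemma 6 from $z_0$ to $y$ gives $u(y)\ge\frac9{16}u(z_0)$. Lemma 7 therefore yields
$$u(z)\le\tfrac{16}9(1+64\pi)\,u(\zeta)\le360\,u(\zeta)\qquad(z\in K,\ y\in B,\ \zeta\in[z,y]).$$
By Cauchy–Schwarz,
$$\int_Ku^2(f-c)^2\le\frac{360^2}{|B|}\int_\Omega\int_B|z-y|\Big(\int_{[z,y]}u^2|\nabla f|^2\Big)\,dy\,dz .$$

Substitute $y=\zeta+se$ and $z=\zeta-te$, with $s,t>0$ and $e\in\mathbb S^1$. The right side becomes $360^2\int_\Omega u^2|\nabla f|^2\,\mathcal K\,d\zeta$, where
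$$\mathcal K(\zeta)=\frac1{|B|}\int_{\mathbb S^1}\int_0^\infty\!\!\int_0^\infty(s+t)^2\,\mathbf 1_B(\zeta+se)\,\mathbf 1_\Omega(\zeta-te)\,ds\,dt\,de .$$
Use $(s+t)^2\le Ds+Dt$. For the first term, $\int dt\le D$, and the remaining integral is $|B|$ in polar coordinates. For the second, $\int ds\le\delta/2$, and the remaining integral is $|\Omega|$. Since $|\Omega|\le3rD$,
$$\mathcal K\le D^2+\frac{8D|\Omega|}{\pi\delta}\le\Big(1+\frac{384}\pi\Big)D^2\le124D^2 .$$
Finally, $360^2\cdot124<2\cdot10^7$. ∎

*Proof of Theorem 1.* By monotonicity in $\alpha$ and [PW], $\lambda_2\ge\pi^2/D^2$. If $\lambda_2\ge2\lambda_1$, then $\Gamma\ge\pi^2/(2D^2)$. So assume $\lambda_2<2\lambda_1$.

Let $u_2$ be a normalized second eigenfunction and put $f=u_2/u$. Integration by parts gives $\int u^2|\nabla f|^2=\Gamma$. With $c$ from Lemma 8, put $\phi=u_2-cu$. Then
$$\|\phi\|_2^2=1+c^2,\qquad Q(\phi)\le2\lambda_1\|\phi\|_2^2 .$$

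Up to a null set, $\Omega\setminus K$ is parametrized injectively by $\xi-t\nu(\xi)$, with $\xi\in\partial\Omega$ and $0<t<T(\xi)$. Here $T$ is the smaller of $\delta$ and the distance to the cut locus along the normal. The Jacobian $J=1-\kappa t$ lies in $(0,1]$ and decreases in $t$. On each normal segment, therefore,
$$\phi(t)^2J(t)\le2\phi(0)^2+2t\int_0^T|\nabla\phi|^2J .$$
Integrating and using (2),
$$\int_{\Omega\setminus K}\phi^2\le\max\Big\{\frac{2\delta}\alpha,\delta^2\Big\}Q(\phi)\le\max\Big\{\frac{8\delta}r,\frac{12\delta^2}{r^2}\Big\}\|\phi\|_2^2=\frac12\|\phi\|_2^2 .$$
Lemma 8 now gives $\frac12\le\int_K\phi^2\le2\cdot10^7D^2\,\Gamma$. ∎

## 4. Thin convex domains

Write points as $(x,y)\in\mathbb R\times\mathbb R^m$, where $m=n-1$. Fix $L>0$. For a finite signed measure $\sigma$ on $[0,L]$, let $E_j(\sigma)$ be the $j$th eigenvalue in $L^2(0,L)$ of the form
$$\int_0^L\psi'^2\,dx+\int_{[0,L]}\psi^2\,d\sigma,\qquad\psi\in H^1(0,L).$$
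Atoms at the endpoints act as Robin parameters. Since $H^1(0,L)$ embeds compactly in $C[0,L]$, each $E_j$ is continuous along weak-* convergent sequences of measures.

Let $P(x,y)$ be the point of $[0,L]$ nearest to $x$. We call convex domains $\Omega_\varepsilon$, $\varepsilon\to0$, a *thin family with limit $\sigma$* if the following two conditions hold.

**(H1)** For a constant $C$ and $\varepsilon'=\varepsilon-C\varepsilon^2$,
$$(0,L)\times(-\varepsilon',\varepsilon')^m\subset\Omega_\varepsilon\subset(-C\varepsilon,L+C\varepsilon)\times(-\varepsilon,\varepsilon)^m .$$

**(H2)** With $\nu_y$ the $y$-component of $\nu$, the signed measures
$$s_\varepsilon=(2\varepsilon)^{-m}\Big(1-\frac{y\cdot\nu_y}\varepsilon\Big)\mathcal H^m\big|_{\partial\Omega_\varepsilon}$$
have bounded total variation, and $P_*s_\varepsilon\to\sigma$ in total variation.

**Proposition 9.** For a thin family with limit $\sigma$ and each $j$,
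$$\lambda_j(\Omega_\varepsilon,\alpha)=\frac{m\alpha}\varepsilon-\frac{m\alpha^2}3+E_j(\alpha\sigma)+o(1),\tag{4}$$
uniformly for $\alpha$ in bounded subsets of $[0,\infty)$.

*Proof. Step 1: removing the divergent term.* Let $\mu_\varepsilon$ be $(2\varepsilon)^{-m}$ times Lebesgue measure on $\Omega_\varepsilon$. Put $g=-\alpha|y|^2/(2\varepsilon)$, so that $e^{2g}=1+O(\varepsilon)$. For $f\in H^1(\Omega_\varepsilon)$, integration by parts gives
$$Q(e^gf)=\int_{\Omega_\varepsilon} e^{2g}\big(|\nabla f|^2-(\Delta g+|\nabla g|^2)f^2\big)+\int_{\partial\Omega_\varepsilon}e^{2g}(\alpha+g_\nu)f^2 .$$
Thus the numbers $\lambda_j-m\alpha/\varepsilon$ are the min–max values of $\mathcal A/\mathcal B$, where
$$\mathcal A(f)=\int e^{2g}\Big(|\nabla f|^2-\frac{\alpha^2|y|^2}{\varepsilon^2}f^2\Big)d\mu_\varepsilon+\alpha\int e^{2g}f^2ds_\varepsilon,\qquad \mathcal B(f)=\int e^{2g}f^2d\mu_\varepsilon .$$

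*Step 2: averaging.* Let $\bar f(x)$ be the mean of $f(x,\cdot)$ over $(-\varepsilon',\varepsilon')^m$. Put $\tilde f=\bar f\circ P$ and $N=\int|\nabla f|^2d\mu_\varepsilon$. With norms taken on $(0,L)$,
$$\|\bar f'\|_2^2\le(1+C\varepsilon)N,\qquad\|\bar f\|_\infty^2\le C(N+\|\bar f\|_2^2).\tag{5}$$

Divide $[0,L]$ into intervals $I$ of length between $\varepsilon$ and $2\varepsilon$, and let $\Omega_I=\Omega_\varepsilon\cap P^{-1}(I)$. These convex sets have inradius and diameter comparable to $\varepsilon$. After scaling they are uniformly bi-Lipschitz images of a ball. If $c_I$ is the mean of $\bar f$ on $I$, the Poincaré and trace inequalities give
$$\varepsilon^{-2}\int_{\Omega_I}|f-c_I|^2+\varepsilon^{-1}\int_{\partial\Omega_I}|f-c_I|^2\le C\int_{\Omega_I}|\nabla f|^2 .$$
Also $\sup_I|\bar f-c_I|^2\le C\varepsilon^{1-m}\int_{\Omega_I}|\nabla f|^2$, so we may replace $c_I$ by $\tilde f$ in this inequality. Summing over $I$, and using $|y|\le\sqrt m\,\varepsilon$, we get
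$$\int|f-\tilde f|^2d\mu_\varepsilon\le C\varepsilon^2N,\qquad\int|f-\tilde f|^2d|s_\varepsilon|\le C\varepsilon N.\tag{6}$$

By (H1), $P_*\mu_\varepsilon\to dx$ and $P_*(\varepsilon^{-2}|y|^2\mu_\varepsilon)\to\frac m3dx$ in total variation. Combine these limits with (H2), (5), (6) and Cauchy–Schwarz. With $\eta=\alpha\sigma-\frac{m\alpha^2}3dx$, we obtain, uniformly in $f$,
$$\begin{aligned}\mathcal A(f)&=N+\int\bar f^2d\eta+o(1)\,(N+\|\bar f\|_2^2),\\ \mathcal B(f)&=\|\bar f\|_2^2+o(1)\,(N+\|\bar f\|_2^2).\end{aligned}\tag{7}$$

*Step 3: min–max.* Take $f=\psi\circ P$, with $\psi$ in the span of the first $j$ eigenfunctions for $\eta$. Then $\bar f=\psi$ and $N\le\|\psi'\|_2^2$. So (7) gives $\lambda_j-m\alpha/\varepsilon\le E_j(\eta)+o(1)$.

Conversely, let $e^gf$ lie in the span of the first $j$ eigenfunctions of $\Omega_\varepsilon$. The upper bound gives $\mathcal A(f)\le C\mathcal B(f)$. One-dimensional interpolation and (5) give $|\int\bar f^2d\eta|\le\frac14N+C\|\bar f\|_2^2$. By (7), for small $\varepsilon$,
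$$N\le C\|\bar f\|_2^2.\tag{8}$$
Hence $f\mapsto\bar f$ is injective on this $j$-dimensional space. By (5), (7) and (8),
$$\frac{\|\bar f'\|_2^2+\int\bar f^2d\eta}{\|\bar f\|_2^2}\le\frac{\mathcal A(f)}{\mathcal B(f)}+o(1)\le\lambda_j-\frac{m\alpha}\varepsilon+o(1).\tag{9}$$
Min–max gives the matching lower bound. All estimates are uniform for bounded $\alpha$. ∎

The diameters of a thin family tend to $L$. They can be made exactly $L$ by dilations with factors $t\to1$. This does not change the limits of the gaps, because $\lambda_j(t\Omega,\alpha)=t^{-2}\lambda_j(\Omega,t\alpha)$ and (4) is uniform in $\alpha$.

We need three families. In each, (H1) is immediate, and the computation of $\sigma$ verifies (H2).

**Stadiums ($n=2$).** Let $\Omega_\varepsilon$ be the $\varepsilon$-neighbourhood of $[0,L]\times\{0\}$. The measure $s_\varepsilon$ vanishes on the straight sides. Each semicircle has mass $\frac12\int_{-\pi/2}^{\pi/2}(1-\sin^2\theta)\,d\theta=\frac\pi4$. So
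$$\sigma=\tfrac\pi4(\delta_0+\delta_L).\tag{10}$$

**Pentagons ($n=2$, $L=1$).** For $F>0$ and $\ell\ge0$, take the convex polygon with vertices
$$(-\ell\varepsilon,0),\qquad(0,\pm\varepsilon),\qquad\big(1,\pm(\varepsilon-F\varepsilon^2)\big).$$
It is a trapezoid when $\ell=0$. On the long sides, $1-y\nu_y/\varepsilon=\varepsilon Fx+O(\varepsilon^4)$. The right end has mass $1-F\varepsilon$. The left end has length $2\varepsilon\sqrt{1+\ell^2}$, and the integral of $y\nu_y$ over it is $\ell\varepsilon^2$. So
$$\sigma=Fx\,dx+\Big(\sqrt{1+\ell^2}-\frac\ell2\Big)\delta_0+\delta_1.\tag{11}$$

**Bevelled rods ($n\ge3$).** Let $V\in C^\infty[0,L]$ be arbitrary, and put $c_*=(2-\sqrt2)/4$. Choose $T(x)=M(1+x^2)$ with $M>0$ so large that $A=(V+c_*T)/m$ is positive and convex. Define $\Omega_\varepsilon$ by
$$0<x<L,\qquad|y_i|<\varepsilon-\varepsilon^2A(x)\quad(1\le i\le m),\qquad y_1+y_2<2\varepsilon-\varepsilon^2(2A+T)(x).$$
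This set is convex, since $A$ and $T$ are convex. Each cross-section is a cube with one bevel, whose legs have length $\varepsilon^2T(x)$. The lateral faces have slope $O(\varepsilon^2)$ in $x$. The contributions to $\sigma$ are as follows.

- Each of the $2m$ large faces of a section has measure $(2\varepsilon)^{m-1}(1+O(\varepsilon))$. On them, $1-y\cdot\nu_y/\varepsilon=\varepsilon A+O(\varepsilon^4)$. Together they contribute $mA\,dx$.
- The bevel has measure $\sqrt2\,\varepsilon^2T(2\varepsilon)^{m-2}(1+O(\varepsilon))$. On it, $1-y\cdot\nu_y/\varepsilon=1-\sqrt2+O(\varepsilon)$. It contributes $-c_*T\,dx$.
- Each end contributes a unit atom.

Therefore
$$\sigma=V\,dx+\delta_0+\delta_L.\tag{12}$$
Every finite signed measure on $[0,L]$ is the weak-* limit of a sequence of measures of the form (12). So for $n\ge3$, convexity places no restriction on the effective potential.

## 5. The counterexamples

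### Proof of Theorem 2

We use the planar measures (10) and (11). For $n\ge3$, approximate the chosen measure by measures (12). By continuity of the $E_j$, the strict inequalities below persist, and a diagonal sequence gives the limit in (a).

**(a)** Take $L=D$ in (10). By (4), the gaps tend to $\gamma(D,\pi\alpha/4)$.

**(b)** In (11) take $\ell=F^2$, and write $\alpha=s/F$ with $s>0$. The measure $\alpha\sigma$ has density $sx$. As $F\to\infty$, its atom at $0$ tends to infinity and its atom at $1$ tends to zero. Hence $E_j(\alpha\sigma)\to e_j(s)$, where $e_j(s)$ are the eigenvalues of
$$-\psi''+sx\psi=e\psi,\qquad\psi(0)=0,\quad\psi'(1)=0 .$$
They are simple and analytic in $s$, and
$$e_j'(0)=2\int_0^1x\sin^2\frac{(2j-1)\pi x}2\,dx=\frac12+\frac2{(2j-1)^2\pi^2}.$$
Thus $(e_2-e_1)'(0)=-16/(9\pi^2)<0$.

Choose $0<s_1<s_2$ with $(e_2-e_1)(s_1)>(e_2-e_1)(s_2)$. Fix $F$ large, and then $\varepsilon$ small. By (4), the claim holds with $\alpha_i=s_i/F$.

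**(c)** Now take $\ell=0$, again with $\alpha=s/F$. As $F\to\infty$, $E_2(\alpha\sigma)$ tends to the second Neumann eigenvalue $e(s)$ of $-d^2/dx^2+sx$ on $(0,1)$.

Let $\varphi_0=1$, $\varphi_k=\sqrt2\cos k\pi x$ for $k\ge1$, and $c_k=\int_0^1(x-\frac12)\varphi_1\varphi_k$. Then $c_0^2=8/\pi^4$, and $\sum c_k^2\le\frac14$ by Parseval's identity. Second-order perturbation theory gives
$$\frac{\pi^2}2e''(0)=c_0^2-\sum_{k\ge2}\frac{c_k^2}{k^2-1}\ge\frac13\Big(\frac{32}{\pi^4}-\frac14\Big)>0 .$$
So there are $0<s_1<s_2$ with $e(s_1)+e(s_2)>2e\big(\frac{s_1+s_2}2\big)$.

In (4), the term $m\alpha/\varepsilon$ is linear in $s$, and $m\alpha^2/3=O(F^{-2})$. Fix $F$ large, and then $\varepsilon$ small. The same strict inequality then holds for $s\mapsto\lambda_2(\Omega_\varepsilon,s/F)$. ∎

### Proof of Theorem 3

**(a)** Take $L=D$. We use the following case of the Gelfand–Levitan theorem [FY, §1.5]. A strictly increasing real sequence whose $j$th term is $((j-1)\pi/L)^2$ for all large $j$ is the spectrum $(E_j(\eta))_j$ of some measure
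$$\eta=q\,dx+h_0\delta_0+h_1\delta_L,\qquad q\in L^2(0,L),\quad h_0,h_1\in\mathbb R .$$
Choose the first $k+1$ terms negative, with any prescribed positive differences. Approximate $\eta/\alpha$ by measures (12), and apply (4).

**(b)** Choose a smooth $\psi>0$ on $[0,L]$ with $\|\psi\|_2=1$, $\psi'(0)=\alpha\psi(0)$ and $\psi'(L)=-\alpha\psi(L)$. Take $V=\psi''/(\alpha\psi)$ in (12). Then $\psi$ is the ground state for $\alpha\sigma$.

Write the positive ground state of $\Omega_\varepsilon$ as $u_\varepsilon=e^gf$, with $\|\bar f\|_2=1$. By (8) and (9), the functions $\bar f$ are bounded in $H^1$ and form a minimizing family for the limit form. Hence $\bar f\to\psi$ uniformly.

Pick $x_I\in I$ and let $v=u_\varepsilon-\psi(x_I)$. By (6) and (8), the mean of $v^2$ over $\Omega_I$ and its neighbours tends to zero, uniformly in $I$. After dilation by $1/\varepsilon$, these unions are uniformly Lipschitz, and
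$$-\Delta v=\varepsilon^2\lambda_1\big(v+\psi(x_I)\big),\qquad v_\nu=-\varepsilon\alpha\big(v+\psi(x_I)\big)\ \text{ on }\varepsilon^{-1}\partial\Omega_\varepsilon .$$
Both coefficients are $O(\varepsilon)$. The local $L^2$–$L^\infty$ estimate of De Giorgi and Moser, up to the boundary, gives
$$\sup_{\Omega_\varepsilon}|u_\varepsilon(x,y)-\psi(x)|\to0 .$$

Now choose $\psi$ to exceed a level $t$ at $k$ interior points, separated by points where $\psi<t$. For small $\varepsilon$, the set $\{u_\varepsilon>t\}$ has at least $k$ components.

**(c)** Put $\mathcal G=E_2-E_1$. By (4),
$$\frac{\lambda_2}{\lambda_1}=1+\frac\varepsilon{m\alpha}\big(\mathcal G(\alpha\sigma)+o(1)\big).$$
By the density of the measures (12), it suffices to find a measure $\eta$ with $\mathcal G(2\eta)>2\mathcal G(\eta)$. For a suitable rod, the ratio is then larger at $\alpha=2$ than at $\alpha=1$.

Take $L=4$. Let $\eta$ have density $0$ on $(0,2)$, $M$ on $(2,3)$, and $-3\pi^2/16$ on $(3,4)$. Let $M\to\infty$ with $s>0$ fixed. By monotone convergence of forms, the eigenvalues $E_j(s\eta)$ tend to the increasing rearrangement of
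$$\frac{(2i-1)^2\pi^2}{16}\qquad\text{and}\qquad\frac{(2i-1)^2\pi^2}4-\frac{3\pi^2s}{16},\qquad i\ge1 .$$
Thus $\mathcal G(\eta)\to0$, while $\mathcal G(2\eta)\to3\pi^2/16$. Any large $M$ works. ∎

By Lemma 4, the examples in Theorem 2 and in Theorem 3(a),(c) can also be taken smooth and uniformly convex.

## References

[A] L. V. Ahlfors, An extension of Schwarz's lemma, *Trans. Amer. Math. Soc.* 43 (1938), 359–364.

[AC] B. Andrews, J. Clutterbuck, Proof of the fundamental gap conjecture, *J. Amer. Math. Soc.* 24 (2011), 899–916.

[ACH1] B. Andrews, J. Clutterbuck, D. Hauer, Non-concavity of the Robin ground state, *Camb. J. Math.* 8 (2020), 243–310.

[ACH2] B. Andrews, J. Clutterbuck, D. Hauer, The fundamental gap for a one-dimensional Schrödinger operator with Robin boundary conditions, *Proc. Amer. Math. Soc.* 149 (2021), 1481–1493.

[AK] M. S. Ashbaugh, D. Kielty, Spectral gaps of 1-D Robin Schrödinger operators with single-well potentials, *J. Math. Phys.* 61 (2020).

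[BMT] G. Bouchitté, L. Mascarenhas, L. Trabucho, Thin waveguides with Robin boundary conditions, *J. Math. Phys.* 53 (2012).

[CC] X. Cabré, S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains, *Selecta Math.* 4 (1998), 1–10.

[CF] G. Crasta, I. Fragalà, Concavity properties of solutions to Robin problems, *Camb. J. Math.* 9 (2021), 177–212.

[DG] F. De Regibus, M. Grossi, On the critical points of solutions of Robin boundary problems, arXiv preprint, September 2024.

[DS1] G. Dai, Y. Sun, Upper bounds for the ratio of the first two eigenvalues of the Robin Laplacian, arXiv:2511.20988.

[DS2] G. Dai, Y. Sun, Robin eigenvalue ratios: monotonicity on boxes and counterexamples, arXiv:2609.23544.

[FY] G. Freiling, V. Yurko, *Inverse Sturm–Liouville Problems and Their Applications*, Nova Science, 2001.

[K] D. Kielty, Degeneration of the spectral gap with negative Robin parameter, arXiv:2105.02323.

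[L] R. S. Laugesen, The Robin Laplacian — spectral conjectures, rectangular theorems, *J. Math. Phys.* 60 (2019); arXiv:1905.07658.

[PW] L. E. Payne, H. F. Weinberger, An optimal Poincaré inequality for convex domains, *Arch. Rational Mech. Anal.* 5 (1960), 286–292.

[S] R. G. Smits, Spectral gaps and rates to equilibrium for diffusions in convex domains, *Michigan Math. J.* 43 (1996), 141–157.

[YZ] D. Ye, D. Zhang, Concavity properties of Robin solutions on $C^{3,1}$ uniformly convex domains, arXiv:2609.06223.
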